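\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\Skel}{\mathrm{Skel}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{A finite list of singularities for all Weinstein skeleta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

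\begin{abstract}
We prove that in each dimension there is a finite list of isotropic cones such that every Weinstein manifold can be deformed to have a skeleton locally symplectomorphic to cones from the list. No polarization or Maslov data is assumed. The resulting skeleton, as a smooth stratified space with labeled and framed strata, determines the manifold up to symplectomorphism.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Singularities of skeleta}

A Weinstein manifold retracts onto an isotropic cell complex, its skeleton, much as a cotangent bundle retracts onto its zero section. One would like to use the skeleton to turn symplectic questions into questions of differential topology. The obstacle is that a single singular point can hide all of the symplectic topology. If one critical handle is attached to a ball, the germ of the skeleton at the center of the ball remembers the whole Legendrian attaching sphere. One therefore looks for skeleta whose germs come from a fixed finite list.

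Nadler proposed such a list, the arboreal singularities \cite{N13}, and showed that it suffices locally at the level of microlocal sheaves \cite{N15}. Starkston proved that it suffices for four-dimensional Weinstein manifolds \cite{St18}. \'Alvarez-Gavela, Eliashberg and Nadler proved that each dimension has finitely many arboreal germs up to symplectomorphism \cite{AGEN20a}. They also proved that a Weinstein manifold can be deformed to have a positive arboreal skeleton exactly when it has a polarization, that is, a field of Lagrangian planes \cite{AGEN20b}. Arboreal singularities do not suffice in general. By a theorem of \'Alvarez-Gavela, Large and Ward \cite{AGLW25}, an arboreal skeleton forces the Chern classes to satisfy $c_{2k+1}=c_1c_{2k}$ over $\Z[\frac12]$.

Whether some larger class of singularities works for all Weinstein manifolds is left open in \cite[Section 1.3]{AGEN20b}, and related questions are posed in \cite[Section 1.1]{AGLW25}. The expectation stated in \cite{AGEN20b} is that any reasonable class would at least require Maslov data, the tangential structure needed to define Fukaya or microlocal categories. We show that a finite class works with no hypothesis on the tangent bundle.

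\subsection{Main results}

A \emph{Weinstein domain} is a compact manifold with a $1$-form $\lambda$ such that $d\lambda$ is symplectic and the dual vector field $Z$ points outwards along the boundary and has a Morse Lyapunov function. Its skeleton is the union of the stable manifolds of the zeros of $Z$, which we call \emph{cells}. By a \emph{Weinstein manifold} we mean the completion of a Weinstein domain.

Our local models are cones. A \emph{framed complex} in a contact manifold is a closed union of isotropic strata with trivialized symplectic normal bundles. Near each stratum it is required to be the product of that stratum with the cone on a framed complex in a smaller sphere, called the link; see Definition \ref{def:complex}. We write $C(L)\subset\C^j$ for the cone on $L\subset S^{2j-1}$, including its vertex.

\begin{theorem}\label{thm:main}
For each $j\geq0$ there is a finite set $\cS_j$ of framed complexes in $S^{2j-1}$ such that the following holds. Every Weinstein domain, of any dimension $2n$, is Weinstein homotopic to one in which the germ of the skeleton at any point of a cell of dimension $n-j$ is symplectomorphic to the germ at the origin of
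\[
\R^{n-j}\times C(L)\subset T^*\R^{n-j}\times\C^j\qquad\text{for some }L\in\cS_j .
\]
\end{theorem}

Thus finitely many germs occur in each dimension, and the models of codimension $j$ do not depend on $n$. The theorem applies to every smooth complex affine variety. An example is the complement of a smooth anticanonical divisor in $\C P^{14}$, which has neither an arboreal skeleton nor Maslov data \cite{AGLW25}.

The same list solves the relative problem. For a subset $\Lambda$ of the ideal contact boundary $\p_\infty X$, let $\Skel(X,\Lambda)$ be the union of the skeleton of $X$ and the trajectories that make up $\Lambda$.

\begin{theorem}\label{thm:rel}
Let $X$ be a Weinstein manifold and let $\Lambda\subset\p_\infty X$ be a framed complex whose links belong to $\bigcup_j\cS_j$. After a compactly supported Weinstein homotopy, every germ of $\Skel(X,\Lambda)$ is one of the germs in Theorem \ref{thm:main}.
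\end{theorem}

For instance, $\Lambda$ can be any closed Legendrian submanifold, or the skeleton of a Weinstein hypersurface that has been put in the form constructed for Theorem \ref{thm:main}.

The cells of our skeleta are labeled by their links and carry framings. Once the finite list is fixed, these are data of differential topology, and no further symplectic information is needed.

\begin{theorem}\label{thm:det}
Let $X$ and $X'$ be Weinstein manifolds with skeleta as constructed in Theorem \ref{thm:main}. If the skeleta are related by a diffeomorphism preserving cells, labels and framings (Definition \ref{def:diffeo}), then $X$ and $X'$ are exact symplectomorphic.
\end{theorem}

\subsection{Remaining questions}

The sets $\cS_j$ come from a compactness argument. We obtain neither equations for their members nor a bound on their number, so for polarized manifolds the theorem of \cite{AGEN20b} is more precise than ours. It would be useful to have an explicit list. We also do not prove that two skeleta of the same manifold are related by moves from a finite list, or that the manifolds in Theorem \ref{thm:det} are Weinstein homotopic.

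\subsection{Periodic nets}

The proof can be illustrated on a vertex of a ribbon graph at which many edges meet. Identify the circle of directions, minus a point, with the real line, and dilate until the edges are far apart. Attach each edge to the nearest integer, and let one new edge leave each integer that was used. Now shrink the line by a fixed factor and repeat. A bounded number of edges arrives at each integer, and eventually a bounded number of edges remains. The vertex has been replaced by a tree of bounded valence.

In higher dimensions the line becomes the Heisenberg group. The integers become a periodic isotropic complex, which we call the net. It is the lifted skeleton of a page of an open book on a compact quotient of the group. After a normalization and a large dilation, a framed complex looks almost like a linear image of a model in every unit ball, so its local pictures form a compact family. We push the complex into a neighborhood of the net and trap it there. By compactness this takes only finitely many kinds of singularities. What leaves the trap is a piece of the net, which we shrink and trap again. No front projection is used, so the homotopical obstructions to simplifying caustics do not arise.

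Several ingredients have predecessors. The conical structure of stable manifolds is due to Laudenbach \cite{L92}. The idea of spreading out a conical point by a Weinstein homotopy comes from \cite{St18, AGEN20b}, and a top-down description of Weinstein manifolds is developed in \cite{AGEN26}. The open book is the one associated with a divisor in \cite{Bi01, Gi02, CDvK12}; see \cite{AA17, O25} for the position of Legendrians relative to pages and their skeleta. The trap is a form of the operations on Weinstein hypersurfaces in \cite{A12, E18, AGEN20b}, used in the manner of the plugs of \cite{BCHH19}. Our stability argument adapts the scheme of Siebenmann \cite{Si72}. Theorem \ref{thm:main} is analogous to the theorem of Cooper and Thurston that five vertex links suffice to triangulate all closed orientable $3$-manifolds \cite{CT88}.

\subsection{Structure of the article}

In Section \ref{sec:complex} we define framed complexes and prove that they are stable.

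In Section \ref{sec:conical} we reduce Theorems \ref{thm:main} and \ref{thm:rel} to the case of a complex in the boundary of a ball.

In Section \ref{sec:nbhd} we prove Theorem \ref{thm:det}. The later sections do not depend on it.

In Section \ref{sec:bounded} we set up the compactness argument, and in Section \ref{sec:net} we construct the net and the trap.

Finally, in Section \ref{sec:end} we construct the sets $\cS_j$ and complete the proof.

\section{Framed complexes}\label{sec:complex}

In this section we define our singular sets and show that nearby ones are isotopic. Contact structures are cooriented, and spaces of maps carry the compact-open $C^\infty$ topology.

\subsection{Local models}

Let $\lambda_{\rad}$ be the radial Liouville form on $\C^j$, with Liouville field $\frac12w\p_w$. The symplectic normal bundle of an isotropic submanifold $\sigma$ is $\nu(\sigma)=T\sigma^\perp/T\sigma$. In the contact case the symplectic orthogonal is taken inside the contact hyperplanes. A \emph{framing} of $\sigma$ is a conformally symplectic trivialization of $\nu(\sigma)$, up to multiplication by positive functions.

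\begin{definition}\label{def:complex}
The definition is by induction on the ambient dimension. A \emph{link of codimension $j$} is a framed complex $L\subset S^{2j-1}$, possibly empty; for $j=0$ it is the empty set. The cone $C(L)=\{0\}\cup\R_{>0}L$ is stratified by the origin, framed by $\C^j$, and by the cones on the strata of $L$, which inherit their framings. The \emph{model} $M(e,L)$ is the set
\[
\{y=0,\ w\in C(L),\ z=0\}\subset\big(T^*\R^e\times\C^j\times\R,\ dz+y\,dx+\lambda_{\rad}(w)\big)
\]
with the product strata and framings. Its \emph{central stratum} is $\{y=w=z=0\}$.

A \emph{framed complex} in a contact manifold of dimension $2m-1$ is a closed set $\Lambda$ partitioned into framed isotropic submanifolds $\Lambda^e$ of dimension $e\leq m-1$, such that near each point of $\Lambda^e$ some contact chart identifies $\Lambda$ with an open subset of a model $M(e,L)$.
\end{definition}

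Here and below, identifications and equalities of framed complexes include their strata and framings. The sets $\Lambda^{\leq e}$ are closed. A \emph{subcomplex} is a closed union of connected components of strata. It is again a framed complex, and its links are subcomplexes of the original links. By induction, a compact framed complex has finitely many subcomplexes.

Let $\cS$ be a set of links. We say that $\Lambda$ has \emph{type $\cS$} if its charts can be chosen with $L\in\cS$. We call $\cS$ \emph{hereditary} if it contains the link of codimension $0$, all its members have type $\cS$, and all their subcomplexes belong to $\cS$. A stratified and framed subset of a symplectic manifold has type $\cS$ if each of its germs is symplectomorphic to the germ at the origin of some $\R^e\times C(L)$ with $L\in\cS$.

\begin{lemma}\label{lm:models}
Let $\cS$ be hereditary.
\begin{enumerate}
\item The cone over a complex of type $\cS$ in the symplectization has type $\cS$.
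\item If $K\subset(V,d\lambda)$ has type $\cS$ and $\lambda$ vanishes on its strata, then $K\times0$ is a framed complex of type $\cS$ in $(V\times\R,\lambda+dz)$.
\item For $L\in\cS$, the model $M(e,L)$ is a framed complex of type $\cS$. Off the central stratum its links have smaller codimension than $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), the identity
\[
u\,(dz+y\,dx+\lambda_{\rad}(w))=d(uz)-z\,du+(uy)\,dx+\lambda_{\rad}(\sqrt u\,w)
\]
identifies the cone over $M(e,L)$ with an open subset of $\R^{e+1}\times C(L)$. For (ii), write $\lambda=y\,dx+\lambda_{\rad}+dg$ in a symplectic chart. The function $g$ is constant on $K$ near the center, so we may take it to vanish there and use $z+g$ as the last coordinate. Part (iii) follows from the first two.
\end{proof}

\subsection{Admissible Hamiltonians}

In a chart, the contact vector field $X_H$ of a function $H$ is
\begin{equation}\label{eq:field}
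\dot x=H_y,\qquad \dot y=-H_x+yH_z,\qquad \dot w=i\nabla_wH+\tfrac12H_zw,\qquad \dot z=H-yH_y-\lambda_{\rad}(\dot w).
\end{equation}
Hence $X_H$ is tangent to the central stratum and preserves its framing if and only if $H$ and its first and second $w$-derivatives vanish along that stratum. We call $H$ \emph{admissible} for $\Lambda$ if this holds along every stratum. A contact isotopy preserves $\Lambda$ if and only if its Hamiltonian is admissible at all times: by induction on $e$, a flow tangent to all strata preserves the closed sets $\Lambda^{\leq e}$.

The admissible functions form an ideal, so they can be cut off and patched by partitions of unity. They vanish on $\Lambda$, so $X_{\rho H}=\rho X_H$ on $\Lambda$ for any function $\rho$. The same discussion applies in symplectic manifolds, with $z$ omitted, to Hamiltonians that vanish on the stratified set.

\begin{lemma}\label{lm:alex}
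Let $D$ be a compact subset of the central stratum of a model $M$. Let $\chi$ be a contact embedding of a fixed neighborhood of $D$ which preserves $M$ and is close to the inclusion. Then, on a smaller fixed neighborhood of $D$, it is joined to the inclusion by a smooth path of contact embeddings preserving $M$. The path depends continuously on $\chi$ and is constant if $\chi$ is the inclusion.
\end{lemma}

\begin{proof}
We use the Alexander trick. The contactomorphisms $\delta_s(x,y,w,z)=(x,s^2y,sw,s^2z)$ preserve $M$. The map $\chi$ preserves the central stratum $\sigma$ and the bundle $T\sigma^\perp=\{dy=dz=0\}$. So its $w$-component vanishes along $\sigma$, and its $y$- and $z$-components vanish there together with their $w$-derivatives. By Taylor's formula, $\chi_s=\delta_s^{-1}\chi\delta_s$ extends smoothly to $s=0$.

Let $f=\chi|_\sigma$ and let $a(x)$ be the conformal factor of $\chi$ along $\sigma$. Then $\chi_0$ is a contact map with conformal factor $a(x)$. Since $\chi$ preserves the framing of $\sigma$, we have $\chi_0=(f(x),y',\sqrt{a}\,w,z')$. The contact condition reads $dz'+y'df=a\,dz+ay\,dx$, which forces
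\[
z'=az,\qquad y'\,df=ay\,dx-z\,da .
\]
For any embedding $f$ and any positive function $a$, these formulas define a contact map preserving $M$. Interpolate linearly from $(\mathrm{id},1)$ to $(f,a)$, and then follow the path $\chi_s$.
\end{proof}

\subsection{Stability}

\begin{prop}\label{prop:stab}
Let $\Lambda_0\subset Y$ be a framed complex and let $U_1,\dots,U_N$ be open sets covering a compact set $Q$. Consider framed complexes $\Lambda$ equipped with contact embeddings $\chi_a:U_a\to Y$ such that $\chi_a^{-1}(\Lambda)=\Lambda_0\cap U_a$. If the $\chi_a$ are close enough to the inclusions, then a contact isotopy supported in a fixed compact subset of $\bigcup U_a$ makes $\Lambda$ equal to $\Lambda_0$ on a fixed neighborhood of $Q$. The isotopy depends continuously on $(\chi_a)$ and is trivial when the $\chi_a$ are the inclusions.
\end{prop}

\begin{proof}
All neighborhoods in this proof are independent of $(\chi_a)$. We use Lychagin's chart \cite{Ly77}. The graph of a contact embedding near the inclusion is a Legendrian near the diagonal of $Y\times Y\times\R$, and hence is the $1$-jet of a small function. Multiplying that function by $t\rho$, for a cutoff $\rho$, gives a contact isotopy. It ends at the given embedding near any compact set in the interior of $\{\rho=1\}$, and it is trivial wherever the embedding was the identity.

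We first achieve equality near $Q\cap\Lambda_0^{\leq e}$, by induction on $e$. Suppose $\Lambda=\Lambda_0$ near a compact set $A\subset\Lambda_0^{\leq e}$ containing $Q\cap\Lambda_0^{<e}$. The rest of $Q\cap\Lambda_0^e$ is covered by finitely many small closed discs $D\subset\Lambda_0^e$, so it suffices to achieve equality near $A\cup D$.

Choose a slightly larger disc $D'$ inside a chart contained in some $U_a$. The map $\chi_a$ preserves $\Lambda_0$ near $A\cap D'$. Apply Lemma \ref{lm:alex} there and cut off the admissible Hamiltonian. This gives a contactomorphism $\theta$, close to the identity, which preserves $\Lambda_0$ and equals $\chi_a$ near $A\cap D'$. The map $\chi_a\theta^{-1}$ still carries $\Lambda_0$ to $\Lambda$, and it is the identity near $A\cap D'$.

Now cut off $\chi_a\theta^{-1}$ in Lychagin's chart. Use a function $\rho$ equal to $1$ near $D$ whose support meets $\Lambda_0^{\leq e}$ only in $D'$. The resulting contactomorphism $\psi$ is the identity near $A$, and $\psi^{-1}(\Lambda)=\Lambda_0$ near $A\cup D$. Replace $\Lambda$ by $\psi^{-1}(\Lambda)$ and each $\chi_b$ by $\psi^{-1}\chi_b$, and continue.

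At the end, equality holds near $Q\cap\Lambda_0$. Near the remaining compact part of $Q$ both complexes are empty.
\end{proof}

\section{Conical skeleta}\label{sec:conical}

In this section we reduce the construction of skeleta of a given type to the case of a ball. Throughout, $\cS$ is a hereditary set of links.

\subsection{Deformations}

A \emph{deformation} of a Weinstein manifold $(X,\lambda)$ is a family $\lambda+dh_t$, with $h_0=0$ and all $h_t$ supported in one compact set, which has a smooth family of Lyapunov functions with Morse or birth-death critical points. It restricts to a Weinstein homotopy on a large defining domain.

A zero of $Z$ of index $k$ is \emph{standard} if it comes with a chart to $T^*\R^k\times\C^j$ in which
\[
\lambda=2p\,dq+q\,dp+\lambda_{\rad}(w),\qquad Z=2p\p_p-q\p_q+\tfrac12w\p_w .
\]
The factor $\C^j$, transported by the flow, frames the cell of this zero. Using a logarithmic cutoff, we may take the Lyapunov function to be $|p|^2-|q|^2+|w|^2$ plus a constant near the zero. We use two facts from \cite[Chapter 12]{CE12}, combined with Moser's lemma.
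\begin{itemize}
\item[(W1)] Every Weinstein manifold can be deformed so that all its zeros are standard.
\item[(W2)] In a surface one can create a standard source and a standard saddle, joined by exactly one trajectory, by a deformation that changes the form and the Lyapunov function only near a given regular point.
\end{itemize}

A finite set $A$ of zeros is \emph{saturated} if the union of their cells is compact. Attaching thin handles along these cells, in the order of the Lyapunov function, gives a Weinstein subdomain. Its completion $X_A$ is the open union of the unstable manifolds of the zeros in $A$, and we call it the \emph{basin} of $A$.

These notions also make sense in a covering space of $X$. There, every compact set lies in the basin of some saturated set. Indeed, by induction on the critical value, the attaching sphere of any zero lies in such a basin, so the zero belongs to a saturated set; and finite unions of saturated sets are saturated.

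\subsection{Conical pairs}

Suppose that $X$ has standard zeros and that $\Lambda\subset\p_\infty X$ is a framed complex. The closed set $K=\Skel(X,\Lambda)$ is partitioned into framed cells and framed cones over the strata of $\Lambda$. By the \emph{trace} of an invariant set on a space of trajectories we mean the set of its trajectories in that space.

\begin{definition}
The pair $(X,\Lambda)$ is \emph{conical} at a zero, with link $L$, if $K=\R^k\times C(L)$ near the origin of the standard chart, where $\R^k=\{p=0\}$. A complex $\Lambda$ of type $\cS$ is \emph{$\cS$-resolvable} in $X$ if, after a deformation of $X$, the pair is conical at every zero with links in $\cS$.
\end{definition}

For such a resolved pair, $K$ has type $\cS$. On the cone over $\Lambda$ this is Lemma \ref{lm:models}. On a cell it follows by flowing into the standard chart and rescaling.

\begin{lemma}\label{lm:rules}
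Let $\Lambda\subset\p_\infty X$ have type $\cS$.
\begin{enumerate}
\item Resolvability of $\Lambda$ is invariant under contact isotopy.
\item Suppose $A$ is saturated and the pair is conical, with links in $\cS$, at all zeros outside $A$. Then the trace of $K$ on $\p_\infty X_A$ is a framed complex of type $\cS$. If this trace is $\cS$-resolvable in $X_A$, then $\Lambda$ is $\cS$-resolvable in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Lift the contact Hamiltonian to a homogeneous function and cut it off near the skeleton. If $\Psi_t$ is the resulting flow, then $\Psi_t^*\lambda$ is a deformation. Follow it by the pullback under $\Psi_1$ of a deformation resolving the isotoped complex.

(ii) A trajectory in the trace either belongs to $\Lambda$ or converges to a zero outside $A$. In the first case the flow transports a chart of $\Lambda$. In the second case, a slice $\{|q|=\eps\}$ of the standard chart is an open subset of the contactization of $T^*S^{k-1}\times\C^j$. It meets $K$ in $S^{k-1}\times C(L)\times0$, which gives a chart.

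A deformation of $X_A$ extends trivially to $X$. To obtain Lyapunov functions, take a defining domain of $X_A$ containing the support. Patch the inner functions $\phi_t'$ to the outer function $\phi$ by $(1-\beta)\phi_t'+\beta(\phi+C)$, where $\beta$ increases from $0$ to $1$ across a collar and $C$ is large.
\end{proof}

\subsection{Passing a handle}

Let $c$ be a standard zero such that the other zeros form a saturated set. Its unstable manifold defines the \emph{belt sphere} $B\subset\p_\infty X$. A neighborhood of $B$ is identified with a neighborhood of $\{q=0\}$ in the space of trajectories of the linear model. A framed complex is \emph{straight}, with link $L$, if near $B$ it is the trace of $\R^k\times C(L)$. This is equivalent to the pair being conical at $c$.

\begin{lemma}\label{lm:straight}
Let $\Lambda$ be a complex of type $\cS$ defined near $B$. A contact isotopy supported in any given neighborhood of $B$ makes $\Lambda$ straight, with a link of type $\cS$.
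\end{lemma}

\begin{proof}
If $j=0$, general position makes $\Lambda$ disjoint from $B$. Otherwise put $S=S^{2j-1}$. The trajectories with $w\neq0$ are parametrized by $\{|w|=1\}=T^*\R^k\times S$. Change coordinates by the Reeb flow of $S$ for time $p\cdot q$, which fixes $\{q=0\}$ and $\{p=0\}$. The contact form becomes $\alpha_S+p\,dq$.

\emph{Step 1: general position.} Contact Hamiltonians move distinct points independently and in arbitrary directions. After a generic perturbation, $\Lambda$ therefore misses the $(k-1)$-sphere $B\cap\{w=0\}$, and its strata are transverse to $B$. The compact set $\Lambda\cap B$ has dimension at most $j-1$, so generically its projection to $S$ is also injective. Let $L$ be the image.

\emph{Step 2: the link.} Take a chart of $\Lambda$ at a point of $\Lambda^e\cap B$, with model $M(e,L')$. By transversality we may number the coordinates so that $\p q/\p(x_1,\dots,x_k)$ is invertible. Consider the slice $\{y_1=\dots=y_k=0\}\cap\{q=0\}$. Forgetting $x_1,\dots,x_k$ is a local contactomorphism from this slice to the ambient space of $M(e-k,L')$, and it carries $\Lambda\cap B$ to that model. In particular the slice is contact, so its projection to $S$ is also a local contactomorphism. Thus $L$ is a framed complex of type $\cS$, with the framings given by symplectic reduction.

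\emph{Step 3: admissible functions.} In the same chart $y_1,\dots,y_k$ are admissible. Taking combinations of them and using a partition of unity, we find admissible functions $H_1,\dots,H_k$ near $\Lambda\cap B$ such that
\[
\p H_a/\p p_b=X_{H_a}(q_b)=\delta_{ab}\quad\text{on }\Lambda .
\]
By the implicit function theorem and the injectivity in Step 1, their common zero set near $\Lambda\cap B$ is a graph $p=v(q,s)$, $s\in S$. Extend $v$ to $\R^k\times S$. Near $\Lambda\cap B$ the functions $p_a-v_a$ lie in the ideal generated by the $H_a$. So $q\cdot(p-v)$ is admissible near $B$.

\emph{Step 4: straightening.} Let $g_q$ be the time-one map of the contact isotopy of $S$ with Hamiltonian $-q\cdot v(tq,\cdot)$, $t\in[0,1]$. The diffeomorphism $(q,s)\mapsto(q,g_q(s))$ lifts uniquely to a contactomorphism $\Theta$ of $T^*\R^k\times S$. This diffeomorphism carries $q\p_q$ to $q\p_q+X_{-q\cdot v}$. A contact field on $T^*\R^k\times S$ is determined by its projection to $\R^k\times S$, so $\Theta$ carries $X_{q\cdot p}$ to $X_{q\cdot(p-v)}$.

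Hence near $B$ the complex $\Lambda'=\Theta^{-1}(\Lambda)$ is invariant under $(q,p,s)\mapsto(e^tq,e^{-t}p,s)$. Let $t\to-\infty$. Since $p$ is bounded on $\Lambda'$, we get $p=0$ on $\Lambda'$. Since $\Lambda'^{\leq e}$ is closed, it is contained in $\R^k\times L^{\leq e-k}$. Near a point of $\Lambda'^e\cap B$, the stratum $\Lambda'^e$ is then open in $\R^k\times L^{e-k}$, because the dimensions agree. By invariance, $\Lambda'=\R^k\times L$ near $B$ as stratified sets. The framings are invariant and continuous, so they are the product framings.

Finally, the maps $g_{tq}$ join $\Theta$ to the identity through a contact isotopy whose Hamiltonian vanishes on $\{q=0\}$. Cut off the inverse isotopy near the track of $\Lambda\cap B$. The result still preserves $B$, so it brings no other points of $\Lambda$ onto $B$, and it makes $\Lambda$ straight.
\end{proof}

\begin{lemma}\label{lm:replace}
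Suppose the pair is conical at $c$ with link $L$, and that $L$ is $\cS$-resolvable in $\C^j$. Then a deformation supported in an arbitrarily small box around $c$ replaces $c$ by zeros at which the pair is conical with links in $\cS$. The deformation depends only on $L$ and the box.
\end{lemma}

\begin{proof}
Let $\lambda_{\rad}+dh_t$ resolve $L$, with Lyapunov functions $\psi_t$. By the patching used in Lemma \ref{lm:rules}, we may assume $\psi_t=|w|^2$ at infinity. Replacing $h_t$ and $\psi_t$ by $\eps^2h_t(w/\eps)$ and $\eps^2\psi_t(w/\eps)$ makes $h_t$ and $\psi_t-|w|^2$ as $C^1$-small as we wish, with small support.

Choose a box $\{|q|,|p|,|w|\leq2r\}$ near which $K=\R^k\times C(L)$, so small that trajectories leaving it never return. Let $\rho(q,p)$ be a cutoff supported in $\{|q|,|p|<2r\}$ and equal to $1$ on $\{|q|,|p|\leq r\}$. Put
\[
\lambda_t=\lambda+d(\rho h_t),\qquad \phi_t=\phi+\rho\,(\psi_t-|w|^2).
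\]
On $\{|q|,|p|\leq r\}$ the structure is a product and $\phi_t$ is a sum of Lyapunov functions. On the rest of the box, $d\phi_t(Z_t)>0$ by smallness. So this is a deformation. Its zeros in the box are the points $(0,0,w_0)$, where $w_0$ is a zero of the structure on $\C^j$.

At $t=1$, follow a trajectory forwards from a point near a new zero. It obeys the product flow until $|w|=r$ or $|p|=r$. If $p=0$, the trajectory lies in the new set $K$ exactly when $w\in\Skel(\C^j,L)$, and its framing is the product framing. If $p\neq0$, it leaves the box with $p\neq0$. This is clear when $|w|=r$ occurs first, and it follows from smallness when $|p|=r$ occurs first. Such a trajectory is not in $K$. So $K=\R^k\times\Skel(\C^j,L)$ near the new zeros, and the links are those of the resolution of $L$.
\end{proof}

\begin{prop}\label{prop:reduce}
Suppose that for every $j\leq n$, every complex of type $\cS$ in $S^{2j-1}$ is $\cS$-resolvable in $\C^j$. Then for every Weinstein manifold $X$ of dimension $2n$, every complex of type $\cS$ in $\p_\infty X$ is $\cS$-resolvable.
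\end{prop}

\begin{proof}
Make the zeros standard and argue by induction on their number. Apply Lemmas \ref{lm:straight} and \ref{lm:replace} to a zero with the largest critical value. By Lemma \ref{lm:rules}, it remains to resolve a complex of type $\cS$ in the basin of the other original zeros.
\end{proof}

\section{Symplectic neighborhoods of conical skeleta}\label{sec:nbhd}

In this section we prove Theorem \ref{thm:det}. The proof applies to any $X$ and $X'$ that are conical at all zeros, with $\Lambda=\varnothing$. Let $K$ and $K'$ be their skeleta. The flow extends each standard chart to a symplectic chart on a neighborhood of the whole cell, in which the skeleton is $\R^k\times C(L)$.

\begin{definition}\label{def:diffeo}
A \emph{framed diffeomorphism} $f:K\to K'$ is a homeomorphism such that:
\begin{enumerate}
\item $f$ and $f^{-1}$ are locally restrictions of smooth maps;
\item $f$ takes each cell onto a cell with the same link;
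\item in the charts of corresponding cells, $w\circ f=w+O(|w|^2)$ on $K$.
\end{enumerate}
\end{definition}

\subsection{The symplectic germ}

\begin{prop}\label{prop:germ}
If there is a framed diffeomorphism $f:K\to K'$, then there is a symplectomorphism $F$ between neighborhoods of $K$ and $K'$ that takes $K$ to $K'$, with strata and framings.
\end{prop}

\begin{proof}
We treat the cells in order of dimension. Suppose $F$ is defined near a subcomplex $K_-$ and agrees there with $f$ on $K$. Let $\sigma$ be the next cell. Identify neighborhoods of $\sigma$ and $f(\sigma)$ by the cotangent lift of $f|_\sigma$ times the identity of $\C^j$. Then $F$ is defined near the complement of a compact subset of $\sigma$, and it fixes that part of $\sigma$ pointwise.

Put $\delta_s(q,p,w)=(q,s^2p,sw)$. As in Lemma \ref{lm:alex}, the maps $\delta_s^{-1}F\delta_s$ extend smoothly to the identity at $s=0$. This isotopy has a Hamiltonian vanishing on $\sigma$, which is admissible. Multiply it by a function of $q$ that vanishes on a large compact set and equals $1$ outside a larger one. The time-one map extends the germ of $F$ along $K_-$ to a germ along $K_-\cup\sigma$, with $F=f$ on $\sigma$.

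It remains to adjust $f$. The framed diffeomorphism $g=F^{-1}f$ is the identity on $\sigma$ and near $K_-$. Extend it to a neighborhood of $\sigma$ in $\R^k\times\C^j$, as the identity near the end of $\sigma$. Its $w$-component is $A(q)w+O(|w|^2)$, where $A(q)$ is the identity on the span of $C(L)$. Adding $(1-A(q))w$ does not change $g$ on $K$, so we may assume that $A=1$.

Now $\delta_s^{-1}g\delta_s$ joins the identity to $g$ through framed diffeomorphisms of $K$ near $\sigma$. The generating vector fields are tangent to the cells, and in the chart of each cell their $w$-component is $O(|w|^2)$ on $K$. Both properties survive multiplication by a cutoff. We obtain a framed diffeomorphism $\theta$ of $K$ that equals $g$ near $\sigma$ and the identity near $K_-$. Then $f\theta^{-1}$ agrees with $F$ near $K_-\cup\sigma$, which completes the inductive step.
\end{proof}

\subsection{Completions}

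\begin{proof}[Proof of Theorem \ref{thm:det}]
We use the Mazur trick, as in \cite{Co14}. Let $F$ be given by Proposition \ref{prop:germ}. The closed form $F^*\lambda'-\lambda$ vanishes on the cells. Its local primitives can be normalized to vanish on $K$, so it is exact near $K$.

Choose defining domains $W$ and $W'$ on which $F$ and $F^{-1}$ are defined and exact, and put $F_\tau=Z'^{\tau}\circ F\circ Z^{-\tau}$. These maps are exact symplectic embeddings of the increasing domains $Z^\tau(W)$, and their inverses are defined on the increasing domains $Z'^\tau(W')$. For any compact $Q\subset X$ and large $\tau$ we have $F_\tau(Q)\subset Z'^\tau(W')$, and symmetrically.

Consider maps $\Phi=aF_\tau b$, where $a$ and $b$ are compactly supported Hamiltonian diffeomorphisms. Suppose $b(Q)\subset Z^\tau(W)$ for a compact set $Q$. By Hamiltonian isotopy extension, we can increase $\tau$ and change $a$ without changing $\Phi$ on $Q$. This makes $\Phi$ defined on any prescribed larger compact set $Q_1$. In the same way, by increasing $\tau$ and changing $b$, we make $\Phi^{-1}$ defined on any prescribed compact set without changing it on $\Phi(Q_1)$. Alternating the two steps along exhaustions of $X$ and $X'$ gives an exact symplectomorphism in the limit.
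\end{proof}

\section{Bounded families}\label{sec:bounded}

In this section we show that all complexes of a given finite type can be isotoped into one locally compact family. From now on we fix $m\geq1$ and a finite hereditary set $\cR$ of links of codimension less than $m$. All complexes lie in contact manifolds of dimension $2m-1$ and have type $\cR$. A model now means one of the finitely many models of this dimension with link in $\cR$.

\subsection{Compactness and finiteness}

\begin{definition}
A family $\cF$ of framed complexes in $Y$ is \emph{bounded} if every point has an open neighborhood $U$ and a compact set of contact embeddings $U\to\R^{2m-1}$ such that, for each $\Lambda\in\cF$, the set $\Lambda\cap U$ is the preimage of a model under one of these embeddings. The preimage may be empty.
\end{definition}

Finite unions of bounded families are bounded. So is the family of subcomplexes of one complex, and so is the image of a bounded family under a compact set of contactomorphisms.

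\begin{lemma}\label{lm:finite}
Let $\cF$ be bounded and let $U$ be a neighborhood of a compact set $Q$. There are finitely many complexes defined near $Q$, and a compact set of contactomorphisms, such that each $\Lambda\in\cF$ is carried by one of these maps to one of these complexes on a fixed neighborhood of $Q$. The maps are time-one maps of contact isotopies supported in $U$, and they can be taken arbitrarily $C^0$-close to the identity.
\end{lemma}

\begin{proof}
Cover $Q$ by finitely many sets $U_a\subset U$ as in the definition. Each $\Lambda$ is described on their union by a tuple of embeddings and models, and these tuples lie in a compact space. The condition that a tuple defines a framed complex, meaning that the preimages agree on overlaps, is closed. Indeed, the sets $M^{\leq e}$ are closed and the framings are continuous along strata. Apply Proposition \ref{prop:stab}, with slightly smaller $U_a$, on a closed neighborhood of each such tuple, and pass to a finite subcover.
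\end{proof}

\subsection{The Heisenberg group}

The complement of a point in $S^{2m-1}$ is contactomorphic to $\HH=\C^{m-1}\times\R$ with the form $\alpha=dz+\lambda_{\rad}$. This form is left-invariant for the product
\[
(v,z)(v',z')=\big(v+v',\,z+z'-\tfrac12\omega(v,v')\big).
\]
A linear map $\ell$ with $\ell^*\omega=a\omega$, $a>0$, induces the contact automorphism $(v,z)\mapsto(\ell v,az)$. Among these are the dilations $\delta_s(v,z)=(sv,s^2z)$. We fix a left-invariant distance that $\delta_s$ multiplies by $s$, and the lattice
\[
\Gamma=\sqrt{8\pi}\,(\Z+i\Z)^{m-1}\times2\pi\Z .
\]
Note that $\delta_2(\Gamma)\subset\Gamma$. The substitution $z\mapsto z+\frac12x\cdot y$ places each model in $\HH$ as $(\R^e\times C(L))\times0$. There it is invariant under dilations and under left translation by its central stratum.

\begin{prop}\label{prop:zoom}
There is a $\Gamma$-invariant bounded family $\cF_0$ of compact complexes in $\HH$ such that every compact complex of type $\cR$ is contact isotopic to a member of $\cF_0$.
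\end{prop}

We will dilate. For a contact embedding $\chi$ and a point $b$ of its domain, put
\[
\chi_{b,s}(g)=\delta_s^{-1}\big(\chi(b)^{-1}\chi(b\,\delta_sg)\big).
\]
As in Lemma \ref{lm:alex}, this extends smoothly to $s=0$, jointly in $b$. The limit $\chi_{b,0}$ is the automorphism induced by $d\chi$ on the contact hyperplane at $b$. If $\Lambda=\chi^{-1}(M)$ near $b$, then on any given ball, for small $s$,
\begin{equation}\label{eq:zoom}
\delta_s^{-1}(b^{-1}\Lambda)=\chi_{b,s}^{-1}(\text{a left translate of }M).
\end{equation}
We must control both the translates of $M$ and the linear maps $\chi_{b,0}$.

\begin{lemma}\label{lm:translates}
For each ball in $\HH$ there is a compact set of contact embeddings of the ball such that every left translate of a model is, on that ball, the preimage of a model under one of them.
\end{lemma}

\begin{proof}
We use induction on the codimension of the link of $M$. Consider $g^{-1}M$, and let $\sigma$ be the central stratum. Modulo left multiplication by $\sigma$, either $g$ lies in a fixed compact set, or $g=\delta_s^{-1}b$ with $s$ small and $b$ in a fixed compact set disjoint from $\sigma$. The first case is clear.

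In the second case $g^{-1}M=\delta_s^{-1}(b^{-1}M)$. The possible points $b$ are covered by finitely many open sets on which $M$ is either empty or the preimage of a model of smaller codimension under a chart $\chi$. The maps $\chi_{b,s}$, including those with $s=0$, form a compact set and send the ball into a fixed larger ball. Now apply \eqref{eq:zoom} and the inductive hypothesis.
\end{proof}

\subsubsection{Distortion}

The \emph{distortion} of a linear isomorphism of Euclidean spaces is the ratio of its largest and smallest singular values, or $1$ in dimension zero. It is submultiplicative and does not increase on passing to subquotients. The contact hyperplanes of $\HH$ carry the Hermitian metric of $\C^{m-1}$, and this induces a Hermitian metric on each $\nu(\sigma)$. The distortion of a framed complex is the supremum of the distortions of its framings.

The distortion of $M(e,L)$ is controlled by that of $L$ in the round sphere, and a compact complex is covered by finitely many relatively compact charts. By induction on dimension, all these distortions are finite. Let $\kappa_0$ be a bound for our finitely many models.

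\begin{lemma}\label{lm:dist}
There is a constant $\kappa$, depending only on $\cR$ and $m$, such that every compact complex in $\HH$ is contact isotopic to one covered by charts whose differentials have distortion at most $\kappa$ on the contact hyperplanes.
\end{lemma}

\begin{proof}
Suppose the framing at a point of a stratum $\sigma$ has distortion at most $\kappa_1$. We claim that some chart near this point has distortion at most $2\kappa_1$. The contact hyperplane splits orthogonally as $(T\sigma\otimes\C)\oplus\nu(\sigma)$. A unitary map on the first summand taking $T\sigma$ to $\R^e$, together with the symplectically normalized framing on the second, gives a symplectic map to $\C^{m-1}$ of distortion at most $\kappa_1$. It differs from the differential of a given chart by a conformally symplectic map that preserves $\R^e$ and acts on $(\R^e)^\perp/\R^e$ by a positive scalar. Such a map preserves the model, so we may compose the chart with it. This proves the claim.

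It is thus enough to bound the distortion of the framings, which we do by induction on $e$. Suppose it is at most $\kappa_1$ along $\Lambda^{<e}$. By the claim, it is at most $2\kappa_1\kappa_0$ near $\Lambda^{<e}$, hence on $\Lambda^e$ outside a compact set. Let $\rho$ be a compactly supported cutoff on $\Lambda^e$ equal to $1$ on that set.

Write the normalized framing of $\Lambda^e$ in polar form $e^{S}U$, where $U$ is unitary and $S$ is a symmetric, infinitesimally symplectic endomorphism of $\nu(\Lambda^e)$. Choose a Hamiltonian supported away from $\Lambda^{<e}$ that vanishes along $\Lambda^e$ together with its differential, and whose Hessian on $\nu(\Lambda^e)$ generates $-\rho S$. By \eqref{eq:field}, its time-one map fixes $\Lambda^e$ and changes the framing to $e^{(1-\rho)S}U$. The distortion along $\Lambda^{\leq e}$ is now at most $2\kappa_1\kappa_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zoom}]
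There are only countably many isotopy classes. Indeed, a complex inside a ball of integer radius is described by finitely many charts, with domains from a countable base, that cover the closed ball. Such tuples form a separable metrizable space, and nearby tuples give isotopic complexes by Proposition \ref{prop:stab}. Choose representatives $\Lambda_1,\Lambda_2,\dots$ as in Lemma \ref{lm:dist}.

Let $\mathcal A$ be the compact set of automorphisms of $\HH$ induced by symplectic maps of distortion at most $\kappa$. In \eqref{eq:zoom} we may compose with a dilation of the target, so that $\chi_{b,0}\in\mathcal A$. We can therefore choose $s_i$ so small that the following holds on the ball of radius $i$ about the origin, for every $\gamma\in\Gamma$. The complex $\gamma\,\delta_{s_i}^{-1}\Lambda_i$ is either empty there, or it is the preimage of a translate of a model under an embedding within $C^i$-distance $1/i$ of $\mathcal A$.

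Let $\cF_0$ consist of all the complexes $\gamma\,\delta_{s_i}^{-1}\Lambda_i$. Fix a ball about the origin. For each $i$, only finitely many of these complexes meet it. Hence the embeddings just obtained for large $i$, together with $\mathcal A$, form a compact set on this ball. Boundedness follows from Lemma \ref{lm:translates}.
\end{proof}

\section{Nets and traps}\label{sec:net}

In this section we construct a periodic complex onto which any bounded family can be pushed, and a deformation that traps the family there. From now on we make the following inductive assumption.
\begin{itemize}
\item[$(*)$] For each $j<m$, every complex of type $\cR$ in $S^{2j-1}$ is $\cR$-resolvable in $\C^j$.
\end{itemize}

\subsection{The net}

Let $Y=\Gamma\backslash\HH$, a closed contact manifold.

\begin{prop}\label{prop:net}
There exist:
\begin{enumerate}
\item a Weinstein manifold $(F,\lambda_F)$ of dimension $2m-2$, conical at all zeros with links in $\cR$, with skeleton $G$;
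\item a contact embedding $(P\times(-1,1),\lambda_F+dz)\to Y$, where $P$ is the interior of a defining domain of $F$;
\item a compact set $G'\subset Y$ that is a finite union of submanifolds of dimension at most $m-1$;
\end{enumerate}
such that, for any $z_1\in(-1,1)$, any compact subset of $Y\setminus G'$ can be moved by a contact isotopy of $Y$ into any neighborhood of $G\times z_1$.
\end{prop}

\begin{proof}
The manifold $Y$ is a circle bundle over a complex torus, with connection form $\alpha$. The class $[\omega]/2\pi$ is four times a principal polarization. So $Y$ is the unit circle bundle in the dual of a very ample line bundle, by the theorem of Lefschetz \cite[Chapter 2.6]{GH78}. By Bertini's theorem there is a holomorphic section transverse to zero. We view it as a function $f=a+ib:Y\to\C$. Its differential is complex linear on the contact hyperplanes $\xi$, and $df(R)=if$ for the Reeb field $R$. For $m=1$ this is $f=e^{iz}$.

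Off the zero divisor, $\phi=-\log|f|$ is exhausting and strictly plurisubharmonic, with compact critical set. We make it Morse by a small change of the Hermitian metric. By Gray's theorem this does not change the contact manifold. On each page $\{\arg f=\mathrm{const}\}$, the form $\alpha$ restricts to the Liouville form $-d\phi\circ i$, whose Liouville field is $\nabla\phi$. Let $G'$ be the skeleton of the page $\{b=0,\ a<0\}$.

By the Cauchy--Riemann equations $\nabla_\xi b=i\nabla_\xi a$. So the contact field with Hamiltonian $-b$ is $V=-bR+\nabla_\xi a$, and
\[
V(a)=b^2+|\nabla_\xi a|^2,\qquad V(b)=-ab .
\]
At a zero of $V$ we have $b=0$ and $df|_\xi=0$, hence $a\neq0$ by transversality. Suppose a forward trajectory stays in $\{a\leq0\}$. Then $|b|$ is nondecreasing along it. Its limit points are zeros of $V$, so $b\equiv0$ and $a<0$. On that page $V=|f|\nabla\phi$, so the trajectory lies in $G'$. The open set $\{a>0\}$ is forward invariant, so the flow carries every compact subset of $Y\setminus G'$ into it.

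The Reeb flow identifies $\{a>0\}$ with $\Pi\times(-\frac\pi2,\frac\pi2)$, where $\Pi$ is the page $\{b=0,\ a>0\}$ and $\alpha=\lambda_\Pi+dz$. The contact flow $(Z^{-t},e^{-t})$ contracts compact subsets of this region towards $\Skel(\Pi)\times0$.

Let $P\subset\Pi$ be a large open sublevel set of $\phi$, and let $F$ be its completion. By $(*)$ and Proposition \ref{prop:reduce}, some form $\lambda_F=\lambda_\Pi+dh$ is conical with links in $\cR$. Replacing $h$ by $e^{-\tau}h\circ Z^\tau$ for large $\tau$, we may assume that $h$ is supported in $P$ and that $|h|<\frac1{10}$. Take $z-h$ as the new last coordinate. This gives (ii). The contraction above brings any compact set into the new $P\times(-1,1)$. The corresponding contraction for $\lambda_F$, followed by a translation, brings it as close to $G\times z_1$ as we wish. Cutting off the Hamiltonians extends these isotopies to $Y$.
\end{proof}

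The covering $\HH\to Y$ induces $\Gamma$-coverings $\wt G\subset\wt P\subset\wt F$. Thus $\wt P\times(-1,1)$ is an open subset of $\HH$. By Lemma \ref{lm:models}, each $\wt G\times z$ is a framed complex of type $\cR$. This is the net.

\begin{lemma}\label{lm:engulf}
Let $\cF$ be a $\Gamma$-invariant bounded family of compact complexes in $\HH$, and fix a neighborhood of $G\times z_1$ in $Y$. There is a $\Gamma$-invariant bounded family $\cF'$ of compact complexes lying over this neighborhood, such that each $\Lambda\in\cF$ is contact isotopic to a member of $\cF'$ within a uniformly bounded distance of $\Lambda$.
\end{lemma}

\begin{proof}
Write $G'$ as a finite union of small compact sets. Let $Q\subset\HH$ be a lift of the first one, with a neighborhood $U$ whose $\Gamma$-translates have disjoint closures. Apply Lemma \ref{lm:finite}. Since $2(m-1)<2m-1$, each of the finitely many resulting complexes can be moved off $Q$ by a small isotopy supported near $Q$. We get a compact set of contactomorphisms supported in $U$ such that each member of $\cF$ is moved by one of them off a fixed neighborhood of $Q$.

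For each $\Lambda$, make such a correction in every translate of $U$ that meets $\Lambda$. The corrected complexes and their translates form a bounded family. Repeat this for the other pieces of $G'$, each time with corrections so $C^0$-small that the previous pieces are still avoided uniformly.

All the complexes now lie over one compact subset of $Y\setminus G'$. Apply the lift of the isotopy from Proposition \ref{prop:net}. It is $\Gamma$-equivariant, so it moves points by a bounded distance. For each $\Lambda$ it can be cut off outside the track of $\Lambda$.
\end{proof}

\subsection{The trap}

Consider the surface $\{u>0,\ |z|<1\}$ with the form $u\,dz$. By (W2) there is a family $u\,dz+dh_t$, supported in the rectangle $(2,3)\times(-\frac12,\frac12)$, that creates a standard source and a standard saddle. Its Lyapunov functions $\psi_t$ equal $u$ outside a compact subset of the rectangle.

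At $t=1$, identify the unstable manifold of the source with $(\C,\lambda_{\rad})$. One half of the stable manifold of the saddle is a ray $\ell\subset\C$. The other half crosses $\{u=1\}$ at a point $(1,z_0)$. Fix an open interval $J$ such that $4\times J$ lies in the unstable manifold of the source.

The map $(x,u,z)\mapsto\big(Z_F^{-\log u}(x),z;u\big)$ is a Liouville embedding of
\[
\big(\wt P\times[1,\infty)\times(-1,1),\ \lambda_F+u\,dz\big)
\]
into the symplectization of $\wt P\times(-1,1)$, and hence into $\C^m\setminus0$. Its slice $\wt P\times4\times J$ corresponds to the part of $\HH$ over a neighborhood of $G\times z_1$, for $z_1\in J$.

For a saturated set $A$ of zeros of $\wt F$, let $G_A$ be the union of their cells. The slice $(\wt P\cap\wt F_A)\times4\times J$ is an open subset both of $\p_\infty\C^m$ and of $\p_\infty(\wt F_A\times\C)$. Let $G_A^\ell$ be the trace of $G_A\times\ell$ on the latter. It is a framed complex disjoint from the slice.

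\begin{prop}\label{prop:trap}
Let $\cS\supset\cR$ be hereditary, and let $\Lambda$ be a compact complex in $(\wt P\cap\wt F_A)\times4\times J$. Then $\Lambda$ is $\cS$-resolvable in $\C^m$ provided that:
\begin{enumerate}
\item $\Lambda\sqcup G_A^\ell$ is $\cS$-resolvable in $\wt F_A\times\C$;
\item $G_A\times z_0\subset\HH$ is $\cS$-resolvable in $\C^m$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\rho:\wt F\to[0,1]$ with compact support in $\wt P\cap\wt F_A$, equal to $1$ near $G_A$ and near the projection of $\Lambda$, and such that $d\rho(Z_F)<0$ wherever $0<\rho<1$. A product of two cutoffs, one in a collar of $\wt P$ and one in the end of $\wt F_A$, has these properties. On $\C^m$ put
\[
\lambda_t=\lambda_{\rad}+d(\rho h_t).
\]
The $\wt F$-component of $Z_t$ differs from $Z_F$ by a multiple of the Hamiltonian field of $\rho$, so $d\rho(Z_t)=d\rho(Z_F)\leq0$. On $\{\rho=0\}$ the flow is unchanged. The set $\{\rho=1\}$ is backward invariant, and the flow there is the product flow.

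We check that $\lambda_t$ is a deformation. Extend $u$ from the part over $\operatorname{supp}\rho\times[-\frac34,\frac34]$ to a positive homogeneous function on $\C^m\setminus0$, and smooth it to a Lyapunov function near the origin. Let $\phi_F$ be a lifted Lyapunov function on $\wt F$, and put
\[
\phi_t=u+\rho\,(\psi_t-u+\eps\zeta\phi_F)+C\beta(u)\big(1-\rho\,\eta(z)\big).
\]
Here $\zeta(u,z)$ is supported in the rectangle and equals $1$ near all zeros of the family on the surface. The cutoff $\eta$ is supported in $(-\frac34,\frac34)$ and equals $1$ on $[-\frac12,\frac12]$. The function $\beta$ increases from $0$ to $1$ within $(1,2)$.

Without its last term, $\phi_t$ satisfies the Lyapunov condition off the rectangle, along $\{\rho=0\}$ and, for small $\eps$, along $\{\rho=1\}$. So it can fail only on a compact subset of $\{0<\rho<1\}$ over the rectangle. The last term is nondecreasing along $Z_t$ everywhere and has positive derivative on that subset. Thus $\phi_t$ is Lyapunov for large $C$.

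At $t=1$ the zeros are the origin, $A\times\{\text{source}\}$ and $A\times\{\text{saddle}\}$, and they are standard. The new cells and the backward trajectories of $\Lambda$ follow the product flow. The trajectories of $\Lambda$ stay away from the saddle. So near $A\times\{\text{saddle}\}$ the set $\Skel(\C^m,\Lambda)$ is the product of $G_A$ with the stable manifold of the saddle. Its links there are subcomplexes of links of $G$, so they lie in $\cR$.

The remaining zeros form a saturated set whose basin is isomorphic to $(\wt F_A\times\C)\sqcup\C^m$. The traces on these two pieces are the complexes in (i) and (ii). Lemma \ref{lm:rules} completes the proof.
\end{proof}

\section{Resolution of skeleta}\label{sec:end}

In this final section we show that finitely many new links suffice to resolve everything that enters a trap, and then we iterate the trap. We continue to assume $(*)$.

\subsection{Resolution in a covering space}

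\begin{prop}\label{prop:land}
Let $T$ be a Weinstein manifold of dimension $2m$ with standard zeros, let $\wt T\to T$ be a $\Gamma$-covering, and let $\p_\infty\wt T$ be the induced covering of $\p_\infty T$. Let $A_0$ be a saturated set of zeros of $\wt T$, let $N\subset\p_\infty\wt T$ be a compact set of trajectories in its basin, and let $\cF$ be a $\Gamma$-invariant bounded family in $\p_\infty\wt T$.

Then there is a finite set $\cL$ of links of codimension $m$, with $\cR\cup\cL$ hereditary, such that the following holds. If $\Lambda\in\cF$ is contained in $E\cdot N$ for a finite set $E\subset\Gamma$, then $\Lambda$ is $(\cR\cup\cL)$-resolvable in the basin of $E\cdot A_0$.
\end{prop}

\begin{proof}
Choose a Lyapunov function on $T$ with distinct critical values, and list the zeros $c_1,\dots,c_r$ in increasing order. Let $Y_i\subset\wt T$ be the preimage of a regular level just above $c_i$. We identify $Y_r$ with $\p_\infty\wt T$ and put $Y_0=\varnothing$. Given $E$, put $A=E\cdot A_0$, and let $T_i$ be the basin of the zeros of $A$ lying over $c_1,\dots,c_i$. Then $Y_i\cap T_i$ is an open subset of both $Y_i$ and $\p_\infty T_i$. All complexes and isotopies below are compactly supported in this common subset.

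By descending induction on $i$ we construct complexes $\Lambda_i\subset Y_i$, starting with $\Lambda_r=\Lambda$, with the following properties.
\begin{itemize}
\item[(a)] The complexes $\Lambda_i$, for all $(\Lambda,E)$, and their translates form a bounded family.
\item[(b)] $\Lambda_i\subset E\cdot N_i$, where $N_i\subset Y_i$ is a compact subset of the basin of $A_0$ that does not depend on $(\Lambda,E)$.
\item[(c)] If $\Lambda_i$ is $(\cR\cup\cL)$-resolvable in $T_i$, then so is $\Lambda$ in $T_r$.
\end{itemize}
Finitely many links will be put in $\cL$ at each step. Since $T_0$ is empty, this proves the proposition.

Choose equivariant neighborhoods $U_c\subset Y_i$ of the belt spheres of the lifts $c$ of $c_i$, with disjoint compact closures. Make them so small that $\overline U_c$ lies in the basin of $A_0$ whenever $c\in A_0$. Apply Lemma \ref{lm:finite} to one belt sphere, and then apply Lemma \ref{lm:straight} to each of the finitely many resulting complexes. This gives a compact set of corrections, which we translate to all the $U_c$.

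Use these corrections in $U_c$ for each lift $c\in A$. Then $\Lambda_i$ becomes straight on a fixed neighborhood $O_c\subset U_c$ of the belt sphere, with a link $L$ from a fixed finite set. The corrected family is still bounded.

If $c_i$ has index $0$, put these finitely many links and their subcomplexes in $\cL$. If $c_i$ has positive index, then $L$ has codimension less than $m$, so it is $\cR$-resolvable by $(*)$. In that case apply Lemma \ref{lm:replace} at $c$, with one fixed choice for each $L$. Use a fixed box in $T_i$ so small that all trajectories leaving it reach a compact subset of $O_c$. In both cases, let $\Lambda_{i-1}$ be the resulting trace on $Y_{i-1}$. Property (c) follows from Lemma \ref{lm:rules}.

For (b), take the union of $N_i$ and the sets $\overline U_c$ with $c\in A_0$. Carry it down to $Y_{i-1}$ by the original flow, and add the attaching spheres of these zeros $c$. Call the result $N_{i-1}$. It lies in the basin of $A_0$, because $A_0$ is saturated. It is compact, because $N_i$ meets no belt sphere of a lift outside $A_0$.

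For (a), fix a lift $c$ and suppose first that $c\in A$. The attaching sphere of $c$ and the backward image of $O_c$ form an open set, and on this set $\Lambda_{i-1}$ depends only on $L$. Suppose next that $c\notin A$. The union of the sets $\gamma N_i$ with $c\notin\gamma A_0$ is closed and misses the belt sphere of $c$. So $\Lambda_i$ misses a fixed neighborhood of the belt sphere, and $\Lambda_{i-1}$ misses a fixed neighborhood of the attaching sphere. Finally, off the attaching spheres and the trajectories through the modified boxes, $\Lambda_{i-1}$ is the image of the corrected $\Lambda_i$ under the original holonomy, which is a fixed contactomorphism. These cases give (a).
\end{proof}

\subsection{Conclusion of the proof}

\begin{prop}\label{prop:step}
Under assumption $(*)$, there is a finite set $\cS_m$ of links of codimension $m$ such that $\cR\cup\cS_m$ is hereditary and every complex of type $\cR$ in $S^{2m-1}$ is $(\cR\cup\cS_m)$-resolvable in $\C^m$.
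\end{prop}

\begin{proof}
Let $\cF$ consist of the family $\cF_0$ from Proposition \ref{prop:zoom} and all the complexes $\delta_{1/2}(G_A\times z_0)$ with $A$ saturated. The latter are subcomplexes of one complex, so $\cF$ is bounded. It is $\Gamma$-invariant because $\delta_2(\Gamma)\subset\Gamma$. Every complex of type $\cR$ in the sphere can be moved into $\HH$, and so is isotopic to a member of $\cF$. By Lemma \ref{lm:rules}, it suffices to resolve the members of $\cF$.

By Lemma \ref{lm:engulf}, each $\Lambda\in\cF$ is isotopic to a complex $\Lambda'$, within bounded distance of $\Lambda$, such that the $\Lambda'$ lie in a $\Gamma$-invariant bounded family. Moreover, we can arrange that this family lies in $\Gamma\cdot N$ for a fixed compact set $N\subset\wt P\times4\times J$. Choose a saturated set $A_0$ whose basin contains the projection of $N$ to $\wt F$. Put
\[
E=\{\gamma\in\Gamma:\ \gamma N\cap\Lambda'\neq\varnothing\},\qquad A=E\cdot A_0 .
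\]
Then Proposition \ref{prop:trap} applies to $\Lambda'$ and $A$. Since $G_A=E\cdot G_{A_0}$, the complex $G_A\times z_0$ lies within a distance $D>0$ of $\Lambda$, where $D$ does not depend on $\Lambda$.

Let $T=F\times\C$. The set $\Gamma\cdot N$ and the trace of $\wt G\times\ell$ are disjoint closed subsets of $\p_\infty\wt T$. So the complexes $\Lambda'\sqcup G_A^\ell$ and their translates form a bounded family there. Each of them lies in $E\cdot(N\cup G_{A_0}^\ell)$. Proposition \ref{prop:land} gives one finite set $\cL$ such that condition (i) of Proposition \ref{prop:trap} holds for all $\Lambda\in\cF$ and all hereditary $\cS\supset\cR\cup\cL$.

For such $\cS$, it follows that $\Lambda$ is $\cS$-resolvable as soon as
\[
\Lambda^+=\delta_{1/2}(G_A\times z_0)
\]
is, because $\Lambda^+$ is contact isotopic to $G_A\times z_0$. The complex $\Lambda^+$ again belongs to $\cF$, so we can iterate with the same $\cL$ and the same $D$. If $\Lambda$ lies in the ball of radius $r$ about the origin, then $\Lambda^+$ lies in the ball of radius $(r+D)/2$. After finitely many steps we reach a complex $\delta_{1/2}(G_A\times z_0)$ inside the ball of radius $2D$.

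There are only finitely many such complexes. Let $\cS_m$ consist of $\cL$, these complexes regarded as links in $S^{2m-1}$, and their subcomplexes. A member of $\cS_m$ is resolved by the radial structure on $\C^m$ itself. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:rel}]
Let $\cS_0$ consist of the link of codimension $0$. Define $\cS_m$ inductively by Proposition \ref{prop:step}, with $\cR=\cS_0\cup\dots\cup\cS_{m-1}$. Assumption $(*)$ is trivial for $m=1$, and for larger $m$ it holds by the earlier steps.

The union $\cS=\bigcup_j\cS_j$ is hereditary. A complex in $S^{2j-1}$ has only links of codimension less than $j$, so $\cS$ satisfies the hypothesis of Proposition \ref{prop:reduce} for every $n$. Hence every complex $\Lambda$ of type $\cS$ at infinity of any Weinstein manifold $X$ is $\cS$-resolvable, and after the deformation $\Skel(X,\Lambda)$ has type $\cS$. This is Theorem \ref{thm:rel}. Taking $\Lambda=\varnothing$ and restricting to a large defining domain gives Theorem \ref{thm:main}.
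\end{proof}

\end{document}
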